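\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Cof}{\mathrm{Cof}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\Refl}{\mathrm{Refl}}
\newcommand{\Lift}{\mathrm{Lift}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\img}{\mbox{``}}
\newcommand{\restr}{\upharpoonright}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\qd}[1]{\mbox{}\hfill Q.E.D.#1\medskip}
\newcommand{\step}[2]{\medskip\noindent(#1) \emph{#2}\medskip}

\begin{document}

\title{Martin's Maximum and Mutual Stationarity\\ at All Regular Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
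\maketitle

\begin{abstract}
\textsc{Foreman} and \textsc{Magidor} proved that stationary sets of ordinals of cofinality $\omega$ are mutually stationary, on whatever set of regular cardinals they are placed. We show that their theorem can hold, in the same generality, at cofinality $\omega_1$. The earlier consistency results for uncountable cofinality concern sequences of length $\omega$. Our proof combines Martin's Maximum with a principle of stationary reflection.

\textbf{Theorem: }\emph{If there is a proper class of supercompact cardinals, then the following holds in a class generic extension. For every set $K$ of regular cardinals above $\omega_1$, every sequence $(S_\kappa)_{\kappa\in K}$ of stationary sets $S_\kappa\subseteq\kappa$ of ordinals of cofinality at most $\omega_1$ is mutually stationary.}
\end{abstract}

\section{Introduction}

This paper is about the scope of the theorem with which \textsc{M.~Foreman} and \textsc{M.~Magidor} \cite{FM01} began the theory of \emph{mutual stationarity}. That theorem concerns ordinals of cofinality $\omega$, and it puts no restriction on the cardinals involved or on their number. They asked what happens at other cofinalities. Our aim is to show that at cofinality $\omega_1$ the unrestricted statement is consistent.

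\begin{definition}
Let $K$ be a set of uncountable regular cardinals, and let $S_\kappa\subseteq\kappa$ for $\kappa\in K$. The sequence $(S_\kappa)_{\kappa\in K}$ is \textup{mutually stationary} if each first-order structure $\mathfrak A$ in a countable language with $\sup K+1\subseteq|\mathfrak A|$ has an elementary substructure $\mathfrak B$, called a \textup{witness}, with
$$\forall\kappa\in K\cap|\mathfrak B|\quad \sup(|\mathfrak B|\cap\kappa)\in S_\kappa .$$
\end{definition}

We write $\Cof(\sigma)$ for the class of ordinals of cofinality $\sigma$.

\begin{definition}
Let $\sigma$ be regular and let $K$ be a set of regular cardinals above $\sigma$. Then $\MS(K,\sigma)$ asserts that every sequence of stationary sets $S_\kappa\subseteq\kappa\cap\Cof(\sigma)$, $\kappa\in K$, is mutually stationary.
\end{definition}

The starting point is the following pair of results from \cite{FM01}.

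\medskip
\noindent\textbf{Theorem.} \emph{(i) $\MS(K,\omega)$ holds for every set $K$ of uncountable regular cardinals.}\\
\emph{(ii) In $L$, $\MS(\{\aleph_n\mid 1<n<\omega\},\omega_1)$ fails.}
\medskip

\textsc{Schindler} \cite{Sch} extended (ii) to larger core models. By work of \textsc{Cummings}, \textsc{Foreman} and \textsc{Magidor} \cite{CFM2} and of \textsc{Koepke} and \textsc{Welch} \cite{KW1}, the existence of some $K$ of order type $\omega$ with $\MS(K,\omega_1)$ is equiconsistent with a measurable cardinal. \textsc{Koepke} \cite{Ko} obtained $K=\{\aleph_3,\aleph_5,\dots\}$ from the same hypothesis. For consecutive $\aleph_n$'s more is needed. Using global $\square$ in the core model, \textsc{Koepke} and \textsc{Welch} \cite{KW2} derived from that case an inner model with many measurable cardinals of high Mitchell order. Its consistency was later established by \textsc{Ben-Neria} \cite{BN}:

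\begin{theorem}
Relative to infinitely many supercompact cardinals, it is consistent that $\MS(\{\aleph_n\mid k<n<\omega\},\omega_k)$ holds for all $k<\omega$.
\end{theorem}

Extending a theorem of \textsc{Shelah} in \cite{LS}, he also allowed the cofinalities $\omega$ and $\omega_k$ to be mixed. \textsc{Adolf} and \textsc{Ben-Neria} \cite{AB} treated the successors of singular cardinals $\aleph_{\omega\cdot n+1}$, answering a question of \textsc{Woodin}. All of these consistency results are for sequences of length $\omega$. We remove the restriction on the length altogether.

\begin{theorem}\label{Main}
Suppose there is a proper class of supercompact cardinals. Then there is a class generic extension with the following property. Let $\tau$ be an uncountable regular cardinal, let $K$ be a set of regular cardinals above $\tau$, and for $\kappa\in K$ let $S_\kappa\subseteq\kappa$ be a stationary set of ordinals of cofinality at most $\tau$. Assume that either

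(a) $\tau=\omega_1$; or

(b) $|K|\le\aleph_1$, and only finitely many cofinalities occur in $\bigcup_{\kappa\in K}S_\kappa$.

\noindent Then $(S_\kappa)_{\kappa\in K}$ is mutually stationary, with witnesses of size $\tau$ that include $\tau$.
\end{theorem}

\begin{corollary}\label{Cor}
Relative to a proper class of supercompact cardinals, it is consistent that $\MS(K,\omega_1)$ holds for \textup{every} set $K$ of regular cardinals above $\omega_1$, and that $\MS(K,\sigma)$ holds for every regular $\sigma$ and every set $K$ of at most $\aleph_1$ regular cardinals above $\sigma$.
\end{corollary}

For $\sigma=\omega$ the corollary just quotes \cite{FM01}. The point of the theorem is the case of uncountable $K$. For example, in our model one may prescribe an arbitrary stationary subset of $\kappa\cap\Cof(\omega_1)$ for each regular $\kappa$ between $\omega_1$ and $\aleph_{\omega_1}$, and a single substructure meets all $\aleph_1$ requirements.

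The method used at the $\aleph_n$'s does not reach this example. There a witness is the union of an $\omega$-chain of countably closed structures, and each supremum is settled at a finite stage. Proposition \ref{obstacle} shows that no such chain can exist in general. Nor is it clear how to continue a chain transfinitely. Once the suprema below a singular cardinal $\lambda$ are settled, the supremum at $\lambda^+$ has to be raised without disturbing them, and there is no reason why this should be possible. We show that the partial order of initial parts of a witness nevertheless preserves stationary subsets of $\omega_1$, below a suitable condition. Martin's Maximum then supplies a witness.

Martin's Maximum ($\MM$) is the statement that for every partial order preserving stationary subsets of $\omega_1$, and any $\aleph_1$ dense subsets of it, there is a filter meeting them all. We shall need these results of \textsc{Foreman}, \textsc{Magidor} and \textsc{Shelah} \cite{FMS} and of \textsc{P.~Larson} \cite{La}.

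\begin{theorem}\label{MMfacts}
(i) \textup{\cite{FMS}} If $\kappa$ is supercompact, then some forcing of size $\kappa$ forces $\MM$.

(ii) \textup{\cite{FMS}} $\MM$ implies $2^{\aleph_1}=\aleph_2$ and the Singular Cardinal Hypothesis.

(iii) \textup{\cite{La}} $\MM$ is preserved by any forcing in which all directed sets of size less than $\omega_2$ have lower bounds.
\end{theorem}

Several of our ingredients are familiar. Finitely many suprema are handled from the top down, as by \textsc{Baumgartner} \cite{Ba}. Lemma \ref{preserve} is a version of the preservation of internally approachable stationary sets by closed forcing (see \cite{FMS}, \cite{FM95}). Extending almost all structures by reflecting the set of counterexamples is the device behind the antichain catching arguments of \cite{FMS}. The collapse in Section 3 is a class length version of the one in \cite{BN}. The new part is the treatment of singular cardinals of uncountable cofinality, in (5)--(9) of Section 4.

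Section 2 sets up a class of substructures in which closure under a function passes to all larger structures. Section 3 builds the model. Section 4 proves Theorem \ref{Main}, using only the three properties of the model listed in Theorem \ref{model}, and a reader who grants those may omit their proof. Section 5 gives the obstruction to the earlier method.

\section{Model theoretic prerequisites}

Let $\tau$ be an uncountable regular cardinal. For a set $I\supseteq\tau$ we put
$$[I]^\tau=\{X\subseteq I\mid \tau\subseteq X\text{ and }|X|=\tau\}.$$
A set $E\subseteq[I]^\tau$ is \emph{stationary} if for each $F:I^{<\omega}\to I$ some member of $E$ is closed under $F$. A property holds for \emph{almost all} $X$ if the exceptions form a nonstationary set. As $\tau\subseteq X$, any $\tau$ functions can be coded by one.

We use two standard facts for $\tau\subseteq I\subseteq I'$. If $E\subseteq[I']^\tau$ is stationary, then so is $\{X\cap I\mid X\in E\}$. Given at most $\tau$ finitary functions on $I'$ and $C\subseteq I'$ of size at most $\tau$, for almost all $Z\in[I]^\tau$ the closure of $Z\cup C$ meets $I$ in $Z$.

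A forcing is \emph{$\nu$-closed} if descending sequences of length less than $\nu$ have lower bounds.

\begin{definition}
For a regular cardinal $\nu$, $\Refl(\nu)$ is the following statement. Let $\tau<\nu$ be regular and uncountable, let $I\supseteq\nu$, and let $\mathcal E$ be a family of at most $\nu$ subsets of $[I]^\tau$, each of which is stationary in every $\nu$-closed forcing extension. Then there is $w$ with $\nu\subseteq w\subseteq I$ and $|w|=\nu$ such that $E\cap[w]^\tau$ is stationary in $[w]^\tau$ for all $E\in\mathcal E$.
\end{definition}

For the rest of this section fix $\tau$, an infinite regular $\sigma\le\tau$, and regular cardinals $\theta_i$, $i<\sigma$, with $\theta_0>\tau$ and $\theta_i>2^{\sup_{j<i}\theta_j}$ for $i>0$. Put
$$H_i=H(\theta_i),\qquad H=\bigcup_{i<\sigma}H_i .$$
Every subset of $H_i$ belongs to $H_{i+1}$, and $H$ is closed under sequences of length less than $\sigma$.

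\begin{definition}
A \textup{model} is a set $X\in[H]^\tau$ such that $X\cap H_i\prec H_i$ and $\langle\theta_j\mid j\le i\rangle\in X$ for all $i<\sigma$. A set of models is \textup{cofinal} if each $A\subseteq H$ of size at most $\tau$ is included in one of its members. A property holds of \textup{all sufficiently large} models if the models that lack it are not cofinal.
\end{definition}

If $\chi$ is large, $N\prec H(\chi)$ has size $\tau$, $\tau\subseteq N$ and $\langle\theta_i\mid i<\sigma\rangle\in N$, then $N\cap H$ is a model. So the models are cofinal. A directed union of at most $\tau$ models is a model. Models contain each $H_i$ as an element, and are closed under forming finite sequences.

For a model $B$, a cardinal $\mu$ with $\tau\le\mu<\theta_0$, and $Z\in[\mu]^\tau$, let
$$B[Z]=\{f(s)\mid f\in B\text{ is a function and }s\in Z^{<\omega}\cap\mathrm{dom}(f)\}.$$
This is a model including $B\cup Z$, by the usual Tarski--Vaught argument, since the Skolem functions of $H_i$ are available in $H_{i+1}$. For fixed $B$ and $\mu$ we have $B[Z]\cap\mu=Z$ for almost all $Z$.

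The reason for giving $H$ a height of small cofinality is the next lemma.

\begin{lemma}\label{large}
(i) If $F$ is a partial function from $H$ to $H$, then all sufficiently large models are closed under $F$.

(ii) Suppose that for each $y\in H$ the property $\Phi_y$ holds of all sufficiently large models. Then all sufficiently large models $X$ satisfy $\Phi_y$ for every $y\in X$.

(iii) Let $E_y$ be a set of models for each $y\in H$. If $\{X\mid\exists y\in X\ X\in E_y\}$ is cofinal, then some $E_y$ is cofinal.
\end{lemma}

\pf (i) Each $F_i=F\cap(H_i\times H_i)$ belongs to $H$. Suppose a model $X$ contains all the $F_i$, and $y\in X\cap\mathrm{dom}(F)$. For large $i$ we have $F(y)=F_i(y)\in X$.

(ii) Choose $\{G(y,\alpha)\mid\alpha<\tau\}\subseteq H$ such that every model including this set satisfies $\Phi_y$. Apply (i) to $G$.

(iii) This is the contrapositive of (ii). \qd{}

\begin{definition}
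Let $\nu>\tau$ be regular. A model $X$ is \textup{$\nu$-good} if there is a sequence $\langle x_i\mid i<\sigma\rangle$ of sets of size less than $\nu$ such that $X\subseteq\bigcup_{i<\sigma}x_i$ and all proper initial segments of the sequence belong to $X$.
\end{definition}

\begin{lemma}\label{preserve}
A cofinal set $E$ of $\nu$-good models is stationary in $[H]^\tau$ in every $\nu$-closed forcing extension.
\end{lemma}

\pf Let $q$ force that $\dot F$ is a function from $H^{<\omega}$ to $H$. Consider the sequences $s\in H$ of length less than $\sigma$ whose terms are sets of size less than $\nu$. By recursion on the length of $s$, choose $q_s\le q$ below $q_t$ for all proper initial segments $t$ of $s$, so that $q_s$ decides $\dot F(y)$ for each $y\in H^{<\omega}$ that lies in a term of $s$. There are fewer than $\nu$ such $y$, so this is possible. Let $G(s,y)$ be the value decided.

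By Lemma \ref{large}(i) some $X\in E$ is closed under $G$. Let $\vec x$ witness that $X$ is $\nu$-good, and let $q^*$ be a lower bound for the conditions $q_{\vec x\restr i}$, $i<\sigma$. If $y\in X^{<\omega}$, then $y\in X$, so $y\in x_i$ for some $i$. Hence $q^*$ forces $\dot F(y)=G(\vec x\restr(i+1),y)\in X$. \qd{}

Reflection will be used only through the following consequence. It lets us recover a model from its intersection with $\nu$.

\begin{lemma}\label{coding}{\bf (Coding Lemma)}
Let $\tau<\nu<\theta_0$ and assume $\Refl(\nu)$. Let $\mathcal E$ be a family of at most $\nu$ cofinal sets of $\nu$-good models. Then there is $e:\nu\to H$ such that for each $E\in\mathcal E$ the set
$$\{Z\in[\nu]^\tau\mid e\img Z\in E\text{ and }(e\img Z)\cap\nu=Z\}$$
is stationary.
\end{lemma}

\pf By Lemma \ref{preserve} we may apply $\Refl(\nu)$ with $I=H$, obtaining $w$. Let $e:\nu\to w$ be a bijection. Stationarily many $X\in E\cap[w]^\tau$ are closed under $e$ and $e^{-1}$, and these satisfy $X=e\img(X\cap\nu)$. Their intersections with $\nu$ form a stationary subset of $[\nu]^\tau$. \qd{}

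\section{Reflection together with Martin's Maximum}

\begin{theorem}\label{model}
If there is a proper class of supercompact cardinals, then there is a class generic extension satisfying \textup{ZFC} and:

(I) $\MM$;

(II) $2^\kappa=\kappa^+$ for every uncountable cardinal $\kappa$;

(III) $\Refl(\eta^+)$ for every regular $\eta\ge\omega_2$.
\end{theorem}

We use the absorption property of the L\'evy collapse (see \cite{Cu}, \S14). If $\nu<\kappa<\kappa'$, with $\nu$ regular and $\kappa'$ inaccessible, and $\RR$ is a separative $\nu$-closed forcing of size less than $\kappa'$, then $\RR\times\Col(\nu,[\kappa,\kappa'))$ is forcing equivalent to $\Col(\nu,[\kappa,\kappa'))$.

\medskip
\pf After a preliminary set forcing we may assume that $V$ satisfies $\MM$. There is still a proper class of supercompact cardinals. Define an iteration $\langle\PP_\alpha\mid\alpha\in\mathrm{On}\rangle$, with inverse limits at all limit ordinals, which forces with $\Col(\mu_\alpha,{<}\kappa_\alpha)$ at stage $\alpha$. Here $\kappa_\alpha$ is the least supercompact cardinal above $|\PP_\alpha|$ and above all earlier $\kappa_\beta$. We set $\mu_0=\omega_2$, and for $\alpha>0$ we let $\mu_\alpha$ be the least regular cardinal of $V^{\PP_\alpha}$ that is at least $\sup_{\beta<\alpha}\kappa_\beta$.

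The part of the iteration from $\alpha$ on is $\mu_\alpha$-directed closed in $V^{\PP_\alpha}$. So, as usual, the union of the $\PP_\alpha$ preserves ZFC, and each set in the extension $V[G]$ lies in some $V[G_\alpha]$. The regular cardinals of $V[G]$ from $\omega_2$ on are exactly the $\mu_\alpha$, and $2^{\mu_\alpha}=\mu_\alpha^+=\kappa_\alpha=\mu_{\alpha+1}$.

By Theorem \ref{MMfacts}(iii), each $V[G_\alpha]$ satisfies $\MM$. A partial order that preserves stationary subsets of $\omega_1$ in $V[G]$ lies, together with any given dense sets, in some $V[G_\alpha]$, and it preserves stationary subsets of $\omega_1$ there. This gives (I). Then (II) follows from Theorem \ref{MMfacts}(ii), since the singular cardinals of $V[G]$ are strong limits.

For (III), let $\nu=\eta^+$, so that $\nu=\mu_{\beta+1}$ for some $\beta$. Put $\kappa=\kappa_{\beta+1}$ and $V_1=V[G_{\beta+1}]$. Then $\kappa$ is supercompact in $V_1$. Let $\tau$, $I$, $\mathcal E$ be as in $\Refl(\nu)$. We may assume that $I$ is an ordinal. Choose $\alpha>\beta+2$ so large that $W=V[G_\alpha]$ contains $\mathcal E$ and all subsets of $I^{<\omega}\times I$ in $V[G]$. Write $W=V_1[g][T]$, where $g$ is generic for $\Col(\nu,{<}\kappa)$ and $T$ is generic for a forcing $\RR$ which is $\kappa$-directed closed in $V_1[g]$. Take $\gamma>\kappa,|I|,|\RR|$, and let $j:V_1\to M$ witness that $\kappa$ is $\gamma$-supercompact.

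Let $h$ be $\Col(\nu,[\kappa,j(\kappa)))$-generic over $W$. By absorption in $M[g]$, there is an $M$-generic $\hat g\subseteq\Col(\nu,{<}j(\kappa))$ which extends $g$ and has $M[\hat g]=M[g][T][h]$. So $j$ lifts to $j:V_1[g]\to M[\hat g]$. The set $j\img T$ belongs to $M[\hat g]$, and it is a directed subset of $j(\RR)$ of size less than $j(\kappa)$. It therefore has a lower bound $r$. Since $M[\hat g]$ is closed under sequences of length less than $\nu$ in $W[h]$, the forcing $j(\RR)$ is $\nu$-closed in $W[h]$. Let $\hat T\ni r$ be generic for it over $W[h]$. Then $j$ lifts to $j:W\to M^*=M[\hat g][\hat T]$, and $W[h][\hat T]$ is a $\nu$-closed extension of $W$.

The forcing that adds $h$ and $\hat T$ is still $\nu$-closed in $V[G]$. It keeps each $E\in\mathcal E$ stationary over $V[G]$, and hence also over $W$. Put $w=j\img I$. Then $w\in M^*$, $\nu\subseteq w$, and $|w|=\nu$ in $M^*$. Also $j(\mathcal E)=j\img\mathcal E$. Let $E\in\mathcal E$, and let $F:w^{<\omega}\to w$ lie in $M^*$. Some $X\in E$ is closed under the pullback of $F$ by $j$. Then $j(X)=j\img X$ belongs to $j(E)\cap[w]^\tau$ and is closed under $F$.

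Thus in $M^*$ the set $w$ reflects every member of $j(\mathcal E)$. By elementarity $W$ contains a set as required for $\mathcal E$. By the choice of $\alpha$, it is still as required in $V[G]$. \qd{}

\section{Obtaining mutually stationary sequences}

In this section we assume (I)--(III) of Theorem \ref{model}. By (II), $\eta^\tau=\eta$ whenever $\eta>\tau\ge\omega_1$ and $\eta$ is regular. Fix $\tau$, $K$ and $(S_\kappa)_{\kappa\in K}$ satisfying (a) or (b) of Theorem \ref{Main}. Shrinking the sets, we may assume that each $S_\kappa$ consists of limit ordinals of a single cofinality.

\begin{definition}
Let $\lambda\ge\tau$ be a cardinal. A set $Z\in[\lambda]^\tau$ is \textup{$\lambda$-correct} if $\sup(Z\cap\kappa)\in S_\kappa$ for all $\kappa\in K\cap(Z\cup\{\lambda\})$.

$\Lift(\lambda)$ is the following statement. Whenever $\mu$ is a cardinal with $\tau\le\mu\le\lambda$, and $a\subseteq[\mu]^\tau$ is a stationary set of $\mu$-correct sets, there are stationarily many $\lambda$-correct $Y\in[\lambda]^\tau$ with $Y\cap\mu\in a$.
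\end{definition}

\begin{theorem}\label{lift}
$\Lift(\lambda)$ holds for every cardinal $\lambda\ge\tau$.
\end{theorem}

This gives Theorem \ref{Main}. Given $\mathfrak A$, we may rename its elements above $\sup K$ so that $|\mathfrak A|\subseteq\lambda$ for some cardinal $\lambda>\sup K$. Apply $\Lift(\lambda)$ with $\mu=\tau$ and $a=\{\tau\}$, and take a $\lambda$-correct $Y$ closed under Skolem functions for $\mathfrak A$. Then $Y\cap|\mathfrak A|$ is the universe of a witness.

\medskip
\noindent\textbf{Proof of Theorem \ref{lift}: }We argue by induction on $\lambda$. Fix $\mu$, $a$ and $F:\lambda^{<\omega}\to\lambda$. We need a $\lambda$-correct $Y$, closed under $F$, with $Y\cap\mu\in a$. We may assume $\mu<\lambda$.

\medskip
\emph{Case 1: $\lambda$ is regular.} Choose $\delta$ closed under $F$ with $\mu<\delta<\lambda$, such that $\delta\in S_\lambda$ if $\lambda\in K$, and $\cf(\delta)=\omega$ otherwise. Let $C\subseteq\delta$ be cofinal and of size at most $\tau$, and let $\lambda'=|\delta|$. By $\Lift(\lambda')$ there is a $\lambda'$-correct $Z$ with $Z\cap\mu\in a$ such that the closure $Y$ of $Z\cup C$ under $F$ meets $\lambda'$ in $Z$. Then $\sup Y=\delta$, and every cardinal in $Y$ is at most $\lambda'$. So $Y$ is $\lambda$-correct.

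\medskip
\emph{Case 2: $\lambda$ is singular and $K\cap\lambda$ is bounded in $\lambda$.} Choose a cardinal $\lambda'$ with $\mu\le\lambda'<\lambda$ and $K\cap\lambda\subseteq\lambda'$. By $\Lift(\lambda')$ there is a $\lambda'$-correct $Z$ with $Z\cap\mu\in a$ whose closure $Y$ under $F$ meets $\lambda'$ in $Z$. This $Y$ is as required.

\medskip
\emph{Case 3: $\lambda$ is singular and $K\cap\lambda$ is unbounded in $\lambda$.} This case takes up the rest of the proof. Let $\rho=\cf(\lambda)$. Note that $\tau=\omega_1$ or $\rho\le\omega_1$. Fix a continuous, strictly increasing sequence $\langle\lambda_\xi\mid\xi<\rho\rangle$ of cardinals cofinal in $\lambda$, with $\lambda_0>\mu,\rho$.

Consider the cardinals $\nu=\eta^+$ with $\eta$ regular and $\lambda_0\le\eta<\lambda$. If such a $\nu$ is not in $K$, put $S_\nu=\nu\cap\Cof(\omega)$. Only finitely many cofinalities occur. So there are a regular $\sigma\le\tau$ and a set $J$ of such cardinals, unbounded in $\lambda$, with $S_\nu\subseteq\Cof(\sigma)$ for all $\nu\in J$. We use the notions of Section 2 for this $\sigma$ and some $\theta_0>\lambda$. By (III), the Coding Lemma applies at every $\nu\in J$.

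A \emph{node} is a pair $(X,\nu)$ such that $X$ is a $\nu$-good model, $\nu\in J\cap X$, and $X\cap\nu$ is $\nu$-correct. We call $\nu$ its \emph{level}. Let $\PP$ be the set of nodes, ordered by
$$(Y,\nu')\le(X,\nu)\ \longleftrightarrow\ X\subseteq Y,\ \ \nu\le\nu'\ \text{ and }\ Y\cap\nu=X\cap\nu .$$

\step{1}{Let $\nu\in J$, let $\mu'$ be a cardinal with $\tau\le\mu'<\nu$, and let $c\subseteq[\mu']^\tau$ be a stationary set of $\mu'$-correct sets. Then the models $X$ such that $(X,\nu)$ is a node and $X\cap\mu'\in c$ are cofinal.}

\pf Let $\nu=\eta^+$, and let $A\subseteq H$ have size at most $\tau$. For a large regular $\chi$, take a continuous increasing chain $\langle M_\alpha\mid\alpha<\nu\rangle$ of elementary substructures of $H(\chi)$ of size $\eta$, with
$$\eta\cup A\cup\{\nu,\langle\theta_i\mid i<\sigma\rangle\}\subseteq M_0\qquad\text{and}\qquad\{M_\alpha\}\cup M_\alpha^{<\sigma}\subseteq M_{\alpha+1}.$$
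Pick $\delta\in S_\nu$ with $M_\delta\cap\nu=\delta$, and an increasing sequence $\langle\alpha_i\mid i<\sigma\rangle$ cofinal in $\delta$. Put $x_i=M_{\alpha_i}\cap H_i$. The union of these sets is $M_\delta\cap H$. Since $\cf(\delta)=\sigma$, all proper initial segments of $\vec x=\langle x_i\mid i<\sigma\rangle$ belong to $M_\delta\cap H$. So there is a model $B\subseteq M_\delta$ which includes $A\cup\{\nu\}$ and contains these initial segments.

By $\Lift(\eta)$ there is an $\eta$-correct $Z$ with $Z\cap\mu'\in c$ and $B[Z]\cap\eta=Z$. Let $X=B[Z]$. Then $X\subseteq M_\delta\cap H$, so $\vec x$ shows that $X$ is $\nu$-good. The ordinals $x_i\cap\nu$ belong to $B$ and converge to $\delta$, so $\sup(X\cap\nu)=\delta$. Every cardinal in $X\cap\nu$ is at most $\eta$, and $X\cap\eta=Z$. Hence $X\cap\nu$ is $\nu$-correct. \qd{(1)}

Statements like (1) produce nodes over \emph{some} member of a stationary set. The next claim turns them into statements about extending a \emph{given} node.

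\step{2}{Let $\nu\in J$ and $c^*\subseteq[\nu]^\tau$, and let $Q$ be a set of nodes of level at least $\nu$. Suppose that for every stationary $c\subseteq c^*$ consisting of $\nu$-correct sets,
$$\{Y\mid Y\cap\nu\in c\text{ and }(Y,\nu')\in Q\text{ for some }\nu'\}$$
is cofinal. Then for all sufficiently large models $X$, if $(X,\nu)$ is a node and $X\cap\nu\in c^*$, then $(X,\nu)$ has an extension in $Q$.}

\pf Otherwise the counterexamples $X$ form a cofinal set $E$ of $\nu$-good models. By the Coding Lemma there is $e:\nu\to H$ such that the set $c$ of all $Z\in[\nu]^\tau$ with $e\img Z\in E$ and $(e\img Z)\cap\nu=Z$ is stationary. Its members are $\nu$-correct and belong to $c^*$. By the hypothesis and Lemma \ref{large}(i), there is $(Y,\nu')\in Q$ with $Y$ closed under $e$ and $Z=Y\cap\nu\in c$. Put $X=e\img Z$. Then $X\subseteq Y$ and $X\cap\nu=Y\cap\nu$. So $(Y,\nu')$ extends $(X,\nu)$, although $X\in E$. \qd{(2)}

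\step{3}{For all sufficiently large models $X$, if $(X,\nu)$ is a node and $\nu<\nu'\in J\cap X$, then $(X,\nu)$ has an extension of level $\nu'$.}

\pf For fixed $\nu<\nu'$, apply (2) with $c^*=[\nu]^\tau$ and with $Q$ the set of nodes of level $\nu'$. Its hypothesis holds by (1). Now use Lemma \ref{large}(ii) with $y=(\nu,\nu')$. \qd{(3)}

Fix $A_0\subseteq H$ of size at most $\tau$ which contains $F$, $J$ and $\langle\lambda_\xi\mid\xi<\rho\rangle$, and is such that (3) applies to every model including $A_0$. Let
$$R=\{(X,\nu)\in\PP\mid A_0\subseteq X\text{ and }X\cap\mu\in a\}.$$
This set is closed under extension, and by (1) the models that occur in it are cofinal. All levels exceed $\rho$, so extending a node $(X,\nu)$ never changes $X\cap\rho$. Let $D_\xi$ be the set of nodes of level greater than $\lambda_\xi$. If $(X,\nu)\in R$ and $\xi\in X\cap\rho$, then $D_\xi$ is dense below $(X,\nu)$, by (3).

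\step{4}{Let $p=(X,\nu)\in R$, and let $C$ be a cofinal subset of $X\cap\rho$. If there is a filter on the extensions of $p$ which meets $D_\xi$ for each $\xi\in C$, then the required $Y$ exists.}

\pf Take a directed subset $G$ of the filter, of size at most $\tau$, which still meets these $D_\xi$. Let $X^*$ be the union of the models occurring in $G$, and put $Y=X^*\cap\lambda$. Then $X^*$ is a model containing $F$, so $Y$ is closed under $F$. Also $Y\cap\mu=X\cap\mu\in a$.

Let $\kappa\in K\cap Y$. The least $\xi$ with $\kappa<\lambda_\xi$ belongs to $X^*\cap\rho=X\cap\rho$. So there is $(X',\nu')\in G$ with $\nu'>\kappa$. As $G$ is directed, $Y\cap\nu'=X'\cap\nu'$, which is $\nu'$-correct. Thus $\sup(Y\cap\kappa)\in S_\kappa$. Since $\lambda\notin K$, $Y$ is $\lambda$-correct. \qd{(4)}

If $X\cap\rho$ has countable cofinality for some $(X,\nu)\in R$, then (4) requires only countably many dense sets to be met, and we are finished. We always have $|X\cap\rho|\le\aleph_1$. So we assume from now on that
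$$X\cap\rho\text{ has cofinality }\omega_1\text{ for all }(X,\nu)\in R.\eqno(\ast)$$
By (4) and $\MM$ it is then enough to prove:

\step{5}{For some $p\in R$, forcing with $\PP$ below $p$ preserves stationary subsets of $\omega_1$.}

The difficulty is to find lower bounds. The union of a descending $\omega$-sequence of nodes need not be included in any further node that extends them all. By (1), however, \emph{almost every} correct subset of a singular cardinal $\lambda_\xi$ is the trace of a node. We shall build such a subset $Z$ by means of an auxiliary chain of nodes. The conditions that are to be bounded will not be the members of this chain. They will be decoded from initial segments of $Z$, so that any sufficiently closed node with trace $Z$ extends them all.

Suppose that (5) fails. Call $q\in R$ \emph{bad} if there are a stationary $T\subseteq\omega_1$ and a $\PP$-name $\dot C$ such that
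$$q\Vdash\text{``$\dot C$ is a closed unbounded subset of $\omega_1^V$ disjoint from $T$''}.$$
Every member of $R$ has a bad extension. (If $\omega_1$ is collapsed, let $\dot C$ name a cofinal $\omega$-sequence of successor ordinals, and let $T$ be the set of countable limit ordinals.) So the models occurring in bad nodes are cofinal. By Lemma \ref{large}(iii) there is $\nu_*\in J$ such that $\{X\mid(X,\nu_*)\text{ is bad}\}$ is cofinal. The Coding Lemma gives $e_{\nu_*}:\nu_*\to H$ and a stationary $c_*\subseteq[\nu_*]^\tau$ such that for each $Z\in c_*$,
$$p_Z=(e_{\nu_*}\img Z,\nu_*)\text{ is bad}\qquad\text{and}\qquad(e_{\nu_*}\img Z)\cap\nu_*=Z.$$
Fix $T_Z$ and $\dot C_Z$ showing that $p_Z$ is bad. For $\nu\in J\setminus\nu_*$ put
$$c_\nu=\{Z\in[\nu]^\tau\mid Z\cap\nu_*\in c_*\}.$$

Let $\alpha<\omega_1$. We say that a node $(Y,\nu')$ \emph{passes $\alpha$} if $\nu'\ge\nu_*$, $Y\cap\nu_*\in c_*$, and for some $\beta$ with $\alpha<\beta<\omega_1$,
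$$(Y,\nu')\Vdash\beta\in\dot C_{Y\cap\nu_*}.$$
For $\nu<\nu'$ in $J\setminus\nu_*$ and $c\subseteq c_\nu$, let
$$E(\nu,c,\alpha,\nu')=\{Y\mid(Y,\nu')\text{ is a node that passes }\alpha,\text{ and }Y\cap\nu\in c\}.$$
For fixed $\nu'$ there are at most $\nu'$ triples $(\nu,c,\alpha)$, because $2^{\nu^\tau}=\nu^+\le\nu'$. So for each $\nu'\in J$ above $\nu_*$, the Coding Lemma gives a single map $e_{\nu'}:\nu'\to H$ which works for all those sets $E(\nu,c,\alpha,\nu')$ that are cofinal. Let $e$ be the function $(\nu,\zeta)\mapsto e_\nu(\zeta)$.

For $\nu'\in J\setminus\nu_*$ we say that $Z\in[\nu']^\tau$ \emph{codes a node at $\nu'$} if $(e_{\nu'}\img Z,\nu')$ is a node and $(e_{\nu'}\img Z)\cap\nu'=Z$. Such a $Z$ is $\nu'$-correct. Each $Z\in c_*$ codes the node $p_Z$ at $\nu_*$. The following is immediate from the definition of the ordering.

\step{6}{Let $(Y,\nu)$ be a node with $Y$ closed under $e$. Suppose that $\nu'\in Y$, that $\nu'\le\nu$, and that $Y\cap\nu'$ codes a node $q$ at $\nu'$. Then $(Y,\nu)\le q$.}

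\step{7}{Let $\nu\in J\setminus\nu_*$ and $\alpha<\omega_1$, and let $c\subseteq c_\nu$ be a stationary set of $\nu$-correct sets. Then there is $\nu'\in J$ above $\nu$ such that stationarily many $Z\in[\nu']^\tau$ satisfy $Z\cap\nu\in c$ and code a node at $\nu'$ that passes $\alpha$.}

\pf Let $A\subseteq H$ have size at most $\tau$. By (1) there is a node of level greater than $\nu$ whose model $Y$ includes $A\cup\{\nu_*\}$, is closed under $e$, and has $Y\cap\nu\in c$. By (6) this node extends $p_{Y\cap\nu_*}$, so it forces that $\dot C_{Y\cap\nu_*}$ is unbounded. It therefore has an extension $(Y',\nu')$ that passes $\alpha$. Then $A\subseteq Y'\in E(\nu,c,\alpha,\nu')$ and $\nu'\in Y'$.

As $A$ was arbitrary, Lemma \ref{large}(iii) gives a single $\nu'$ for which $E(\nu,c,\alpha,\nu')$ is cofinal. The claim now follows from the choice of $e_{\nu'}$. \qd{(7)}

\step{8}{For all sufficiently large models $P$ the following holds. Suppose that $(P,\nu)$ is a node, $\nu\ge\nu_*$, $P\cap\nu_*\in c_*$ and $\alpha<\omega_1$. Then there are $(P',\nu'')\le(P,\nu)$ and $\nu'\in P'\cap J$ with $\nu<\nu'<\nu''$ such that $P'\cap\nu'$ codes a node at $\nu'$ that passes $\alpha$.}

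\pf Fix $\nu$ and $\alpha$. Let $Q$ be the set of nodes $(P',\nu'')$ for which there is $\nu'\in P'\cap J$ with $\nu<\nu'<\nu''$ such that $P'\cap\nu'$ codes a node at $\nu'$ that passes $\alpha$. We check the hypothesis of (2) for $Q$ and $c^*=c_\nu$. Given $c$, take $\nu'$ and the stationary set $c'\subseteq[\nu']^\tau$ provided by (7), and take any $\nu''\in J$ above $\nu'$. By (1), cofinally many $P'$ contain $\nu'$, have $P'\cap\nu'\in c'$, and form a node with $\nu''$. For these, $(P',\nu'')\in Q$ and $P'\cap\nu\in c$.

So (2) gives the claim for fixed $\nu$ and $\alpha$. Now use Lemma \ref{large}(ii) with $y=(\nu,\alpha)$. \qd{(8)}

\step{9}{For each limit $\xi<\rho$ there is $F_\xi:\lambda_\xi^{<\omega}\to\lambda_\xi$ with the following property. If $Z$ is $\lambda_\xi$-correct and closed under $F_\xi$, then there is a node $(Y,\nu)$ with $\nu>\lambda_\xi$, $Y$ closed under $e$, and $Y\cap\lambda_\xi=Z$.}

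\pf Otherwise the $\lambda_\xi$-correct sets $Z$ for which there is no such node form a stationary set. This contradicts (1) with $\mu'=\lambda_\xi$, together with Lemma \ref{large}(i). \qd{(9)}

We can now derive a contradiction. Choose $A_1\supseteq A_0\cup\{\nu_*\}$ of size at most $\tau$ such that every model including $A_1$ satisfies (8) and is closed under $(\xi,s)\mapsto F_\xi(s)$. By (1) there is a node $(P_\varnothing,\nu_\varnothing)$ with $A_1\subseteq P_\varnothing$, $\nu_\varnothing>\nu_*$, and $Z_*=P_\varnothing\cap\nu_*\in c_*$. Write $T=T_{Z_*}$ and $\dot C=\dot C_{Z_*}$. Since $p_{Z_*}\in R$ and $\rho<\nu_*$, the set $P_\varnothing\cap\rho=Z_*\cap\rho$ has cofinality $\omega_1$, by $(\ast)$.

We define nodes $(P_s,\nu_s)$ for $s\in\omega_1^{<\omega}$ by recursion. Given $(P_s,\nu_s)$, let $\xi_s$ be the least $\xi$ with $\lambda_\xi>\nu_s$. Then $\xi_s\in P_s\cap\rho$. For $t=s^\frown\langle\alpha\rangle$, use (8) and then (3) to choose $(P_t,\nu_t)\le(P_s,\nu_s)$, a cardinal $\nu'_t\in P_t\cap J$, and a countable ordinal $\beta_t>\alpha$, so that
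\begin{itemize}
\item $\nu_s<\nu'_t<\nu_t$ and $\lambda_{\xi_s}<\nu_t$;
\item $P_t\cap\nu'_t$ codes a node $q_t$ at $\nu'_t$, and $q_t\Vdash\beta_t\in\dot C$.
\end{itemize}
As $T$ is stationary, there is a limit ordinal $\gamma\in T$ with $\beta_t<\gamma$ for all nonempty $t\in\gamma^{<\omega}$. Let $\langle\alpha_n\mid n<\omega\rangle$ be increasing and cofinal in $\gamma$. From here on the subscript $n$ stands for $\langle\alpha_0,\dots,\alpha_{n-1}\rangle$. Thus
$$\sup_{n>0}\beta_n=\gamma,\qquad\text{and}\qquad\nu_n<\lambda_{\xi_n}<\nu_{n+1}\ \text{ for all }n.$$

Let $P=\bigcup_nP_n$. This is a model, and $P\cap\nu_n=P_n\cap\nu_n$ for all $n$. In particular $P\cap\rho=P_0\cap\rho$ has cofinality $\omega_1$. So there is a least $\xi\in P\cap\rho$ above all the $\xi_n$. It is a limit ordinal: if $\xi=\zeta+1$, then $\zeta\in P$, so $\zeta\le\xi_n$ for some $n$, and hence $\xi\le\xi_{n+1}$. Put
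$$Z=P\cap\lambda_\xi .$$

We check that $Z$ is $\lambda_\xi$-correct. Let $\kappa\in K\cap Z$. The least $\zeta$ with $\kappa<\lambda_\zeta$ belongs to $P$, and it is below $\xi$ by continuity. So $\zeta\le\xi_n$ for some $n$, and $\kappa<\nu_{n+1}$. Since $Z\cap\nu_{n+1}=P_{n+1}\cap\nu_{n+1}$ is $\nu_{n+1}$-correct, $\sup(Z\cap\kappa)\in S_\kappa$. There is no requirement at $\lambda_\xi$ itself, which is singular because $\xi<\rho<\lambda_\xi$.

Moreover $Z$ is closed under $F_\xi$, since $A_1\subseteq P$ and $\xi\in P$. By (9) there is a node $(Y,\nu)$ with $\nu>\lambda_\xi$, $Y$ closed under $e$, and $Y\cap\lambda_\xi=Z$. The cardinals $\nu_*$ and $\nu'_n$, $n>0$, belong to $Z$ and so to $Y$. Also $Y\cap\nu_*=Z_*$ and $Y\cap\nu'_n=P_n\cap\nu'_n$. By (6), $(Y,\nu)$ extends $p_{Z_*}$ and every $q_n$, $n>0$.

Therefore $(Y,\nu)$ forces that $\dot C$ is closed, is disjoint from $T$, and contains every $\beta_n$. So it forces $\gamma\in\dot C\cap T$, which is a contradiction. This proves (5) and completes Case 3. \qd{(Theorems \ref{lift} and \ref{Main})}

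\section{Countably closed structures do not suffice}

Call $X\prec H(\chi)$ \emph{internally unbounded} if $\omega_1\subseteq X$, $|X|=\aleph_1$, and each countable subset of $X$ is included in an element of $X$ of size $\aleph_1$. This covers the countably closed structures of size $\aleph_1$, and those that are internally approachable of length $\omega_1$. Let $\Lambda$ be the set of countable limit ordinals, and let $\Lambda^*$ be the set of its countable limit points. The next proposition applies in particular in the model of Theorem \ref{model}. Its proof uses the familiar connection between characteristic functions and scales (see \cite{CFM1}).

\begin{proposition}\label{obstacle}
Assume that $2^\kappa=\kappa^+$ for all uncountable $\kappa$. There are stationary sets $S_\gamma\subseteq\aleph_{\gamma+1}\cap\Cof(\omega_1)$, $\gamma\in\Lambda$, and a parameter $z$, such that for large regular $\chi$ and every internally unbounded $X\prec H(\chi)$ with $z\in X$, the set
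$$D_X=\{\gamma\in\Lambda\mid\sup(X\cap\aleph_{\gamma+1})\in S_\gamma\}$$
contains none of its limit points. In particular $D_X$ is nonstationary.
\end{proposition}

\pf For $\gamma\in\Lambda^*$, order $\prod_{\beta\in\Lambda\cap\gamma}\aleph_{\beta+1}$ modulo bounded subsets of $\gamma$. This product has size $\aleph_{\gamma+1}$ and is $\aleph_{\gamma+1}$-directed, so it has an increasing cofinal sequence $\langle f^\gamma_\eta\mid\eta<\aleph_{\gamma+1}\rangle$. Let $z$ list these sequences. Let $h^\gamma_\delta$ be an exact upper bound of $\langle f^\gamma_\eta\mid\eta<\delta\rangle$ if there is one, and the zero function otherwise.

For $\beta\in\Lambda$, split $\aleph_{\beta+1}\cap\Cof(\omega_1)$ into disjoint stationary sets $S^i_\beta$, $i<\omega_3$. For $\gamma\in\Lambda^*$ and $\delta<\aleph_{\gamma+1}$, the set
$$\{j<\omega_3\mid\exists\beta\in\Lambda\cap\gamma\ \ h^\gamma_\delta(\beta)\in S^j_\beta\}$$
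is countable. As $\aleph_3^{\aleph_0}=\aleph_3$, it has a constant value $u^i_\gamma$ for $\delta$ in some stationary $T^i_\gamma\subseteq S^i_\gamma$. For $\gamma\in\Lambda\setminus\Lambda^*$ put $T^i_\gamma=S^i_\gamma$. The set mapping $i\mapsto\bigcup_{\gamma\in\Lambda^*}u^i_\gamma$ on $\omega_3$ has values of size less than $\aleph_2$. By \textsc{Hajnal}'s theorem \cite{Ha} it has a free set of size $\aleph_3$. So there are distinct $i(\gamma)$, $\gamma\in\Lambda$, with $i(\beta)\notin u^{i(\gamma)}_\gamma$ whenever $\gamma\in\Lambda^*$ and $\beta\ne\gamma$. Put $S_\gamma=T^{i(\gamma)}_\gamma$.

Suppose $\gamma\in D_X$ is a limit point of $D_X$. Let $\delta=\sup(X\cap\aleph_{\gamma+1})$, and let $h(\beta)=\sup(X\cap\aleph_{\beta+1})$ for $\beta\in\Lambda\cap\gamma$. Then $h$ dominates $f^\gamma_\eta$ for all $\eta\in X\cap\delta$. If $g<h$, then by internal unboundedness $g$ is dominated by a member of the product that lies in $X$, and so by some $f^\gamma_\eta$ with $\eta\in X$. Hence $h$ is an exact upper bound of $\langle f^\gamma_\eta\mid\eta<\delta\rangle$, and it agrees with $h^\gamma_\delta$ on a tail. For $\beta\in D_X$ in this tail we get $h^\gamma_\delta(\beta)\in S^{i(\beta)}_\beta$. So $i(\beta)\in u^{i(\gamma)}_\gamma$, a contradiction. \qd{}

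Since $\Lambda$ is not a countable union of nonstationary sets, a witness for this sequence that includes $\omega_1\cup\{z\}$ cannot be the union of an $\omega$-chain of internally unbounded structures in which each supremum is attained at a finite stage.

Finally, we note what remains open. Martin's Maximum was used in Section 4 only to meet the $\aleph_1$ dense sets in (4), and we do not know whether the conclusion of Corollary \ref{Cor} is compatible with CH. For $\tau=\omega_2$ and arbitrary $K$ one would have to meet $\aleph_2$ dense sets, and we do not know whether $\MS(K,\omega_2)$ can hold for all $K$. Large cardinals are necessary for Theorem \ref{Main} by \cite{KW2}, but we have not determined its exact consistency strength.

\begin{thebibliography}{99}

\bibitem{AB} D.~Adolf and O.~Ben-Neria, Rudin--Keisler capturing and mutual stationarity at successors of singulars, arXiv:2212.10686.

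\bibitem{Ba} J.~E.~Baumgartner, On the size of closed unbounded sets, \emph{Ann. Pure Appl. Logic} 54 (1991), 195--227.

\bibitem{BN} O.~Ben-Neria, On singular stationarity I (mutual stationarity and ideal-based methods), \emph{Adv. Math.} 356 (2019), 106790.

\bibitem{Cu} J.~Cummings, Iterated forcing and elementary embeddings, in \emph{Handbook of Set Theory}, Springer, 2010, 775--883.

\bibitem{CFM1} J.~Cummings, M.~Foreman and M.~Magidor, Canonical structure in the universe of set theory: part one, \emph{Ann. Pure Appl. Logic} 129 (2004), 211--243.

\bibitem{CFM2} J.~Cummings, M.~Foreman and M.~Magidor, Canonical structure in the universe of set theory: part two, \emph{Ann. Pure Appl. Logic} 142 (2006), 55--75.

\bibitem{FM95} M.~Foreman and M.~Magidor, Large cardinals and definable counterexamples to the continuum hypothesis, \emph{Ann. Pure Appl. Logic} 76 (1995), 47--97.

\bibitem{FM01} M.~Foreman and M.~Magidor, Mutually stationary sequences of sets and the non-saturation of the non-stationary ideal on $P_\kappa(\lambda)$, \emph{Acta Math.} 186 (2001), 271--300.

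\bibitem{FMS} M.~Foreman, M.~Magidor and S.~Shelah, Martin's Maximum, saturated ideals, and non-regular ultrafilters. Part I, \emph{Ann. of Math.} 127 (1988), 1--47.

\bibitem{Ha} A.~Hajnal, Proof of a conjecture of S.~Ruziewicz, \emph{Fund. Math.} 50 (1961), 123--128.

\bibitem{Ko} P.~Koepke, Forcing a mutual stationarity property in cofinality $\omega_1$, \emph{Proc. Amer. Math. Soc.} 135 (2007), 1523--1533.

\bibitem{KW1} P.~Koepke and P.~D.~Welch, On the strength of mutual stationarity, in \emph{Set Theory: Centre de Recerca Matem\`atica Barcelona, 2003--2004}, Birkh\"auser, 2006.

\bibitem{KW2} P.~Koepke and P.~D.~Welch, Global square and mutual stationarity at the $\aleph_n$, arXiv:0709.4127.

\bibitem{La} P.~Larson, Separating stationary reflection principles, \emph{J. Symbolic Logic} 65 (2000), 247--258.

\bibitem{LS} K.~Liu and S.~Shelah, Cofinalities of elementary substructures of structures on $\aleph_\omega$, \emph{Israel J. Math.} 99 (1997), 189--205.

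\bibitem{Sch} R.~Schindler, More on mutual stationarity, arXiv:math/0104072.

\end{thebibliography}

\end{document}
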